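# Triality for all corner vertex algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gaiotto–Rapčák triality conjecture for the vertex algebras $Y_{L,M,N}[\psi]$, for all labels and all irrational $\psi$. It was known when one label is zero and $\psi$ is generic. We identify $Y_{L,M,N}$ with a truncation of $W_{1+\infty}$ and with the conformal version of the free field algebra of Bershtein, Feigin and Merzon. Its character counts plane partitions with a pit. We also compute the Kac determinant of $W_{1+\infty}$ and, for irrational $\psi$, classify its ideals.

## 1. Introduction

### 1.1. The algebras

Throughout,
$$(h_1,h_2,h_3)=(1,-\psi,\psi-1),\qquad h(b)=b_1h_1+b_2h_2+b_3h_3\quad(b\in\mathbb Z_{\ge0}^3).$$
*Irrational* means $\psi\in\mathbb C\setminus\mathbb Q$. A plane partition is a finite order ideal $\pi\subset\mathbb Z_{\ge0}^3$. It has a *pit* at $b$ if $b\notin\pi$.

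For a superspace $X$, let $\widehat{\mathfrak{gl}}(X)_\psi$ be the universal affine vertex superalgebra for the form $\psi\operatorname{str}(ab)-\frac12\operatorname{Killing}(a,b)$. Let $L,M,N\ge0$ with $N\ge M$, and put $n=N-M$ and $V=\mathbb C^{M|L}$.

For $n\ge1$, let $W^\psi(n,V)$ be the Drinfeld–Sokolov reduction of $\widehat{\mathfrak{gl}}(\mathbb C^n\oplus V)_\psi$ for a principal nilpotent $f\in\mathfrak{gl}_n$. Put $W^\psi(0,V)=\widehat{\mathfrak{gl}}(V)_\psi\otimes(\beta\gamma)^{M}\otimes(bc)^{L}$. In both cases $W^\psi(n,V)$ contains $\widehat{\mathfrak{gl}}(V)_{\psi-1}$. The *corner vertex algebra* is the commutant
$$Y_{L,M,N}[\psi]=\operatorname{Com}\bigl(\widehat{\mathfrak{gl}}(V)_{\psi-1},\,W^\psi(n,V)\bigr).$$
For $N<M$ one sets $Y_{L,M,N}[\psi]=Y_{L,N,M}[1-\psi]$. Gaiotto and Rapčák [GR] take the coset by BRST reduction, and we show that this gives the same algebra.

We write $A(x)$ for the algebra $W_{1+\infty}$ obtained by continuing the principal $W$-algebra of $\mathfrak{gl}_\nu$ to complex rank $\nu=x/h_3$ (see §3).

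### 1.2. What was known

Bershtein, Feigin and Merzon [BFM] studied plane partitions with a pit and were led to $W$-algebras with three integer labels, defined by free fields (see also [LS]). Gaiotto and Rapčák conjectured, from $S$-duality, that $Y_{L,M,N}$ is invariant under simultaneous permutations of the labels and the $h_i$. This *triality* contains Feigin–Frenkel duality and the coset theorem of Arakawa–Creutzig–Linshaw in type $A$. Procházka and Rapčák [PR1, PR2] conjectured that $Y_{L,M,N}$ is a truncation of $W_{1+\infty}$ and agrees with the free field algebras.

The best previous result is due to Creutzig and Linshaw [CL]. They proved triality and the truncation statement when $LMN=0$ and $\psi$ is generic. Their proof uses the simplicity of these algebras. If $LMN>0$, then $\mathfrak{gl}(V)$ is not reductive and $Y_{L,M,N}$ is not simple. The general case is stated as open in [CKLSS, Conjecture 2.2].

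The comparison with free fields is raised in [CL] even for $LMN=0$. The case of $\mathfrak{gl}_{n|1}$ is treated in [CGN, AFN]. Procházka [P] computed the Kac determinant of $W_{1+\infty}$ in low weights and noticed its relation to plane partitions.

### 1.3. Results

**Theorem A.** *Let $\psi$ be irrational, let $\mathbf N=(N_1,N_2,N_3)=(L,M,N)$ be arbitrary, and put $r=\min(L,M,N)$.*

1. *(Triality.) For every $\tau\in S_3$,*
$$Y_{N_1,N_2,N_3}[\psi]\cong Y_{N_{\tau(1)},N_{\tau(2)},N_{\tau(3)}}\bigl[-h_{\tau(2)}/h_{\tau(1)}\bigr].$$
2. *The nonzero proper ideals of $A(h(\mathbf N))$ form a chain $I_0\supsetneq I_1\supsetneq\cdots$, and $Y_{L,M,N}[\psi]\cong A(h(\mathbf N))/I_r$. The ideal $I_r$ is generated by one vector of weight $(L+1)(M+1)(N+1)$.*
3. *The character of $Y_{L,M,N}[\psi]$ is $\sum_{\pi\not\ni\mathbf N}q^{|\pi|}$.*
4. *For $N\ge M$, the relative BRST cohomology of $W^\psi(n,V)\otimes\widehat{\mathfrak{gl}}(V)_{1-\psi}$ is $Y_{L,M,N}[\psi]$ in degree zero and vanishes in all other degrees.*

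The cosets are defined over $\mathbb Q(\psi)$. The case of transcendental $\psi$ therefore gives triality for a formal parameter, over the algebraic closure of $\mathbb C(\psi)$.

**Theorem B.** *For every $\psi\ne0,1$, the Kac determinant of $A(x)$ in weight $d$ equals*
$$\prod_{|\pi|=d}\ \prod_{b\in\pi}\bigl(x-h(b)\bigr)$$
*times a nonzero factor independent of $x$. Thus $A(x)$ is simple if and only if $x\notin\mathbb Z+\mathbb Z\psi$.*

A sequence of colours $\boldsymbol\kappa\in\{1,2,3\}^p$, with $N_i$ entries equal to $i$, defines a Miura homomorphism from $A(h(\mathbf N))$ to $p$ free bosons (§8). Its image is the conformal version of the algebra in [BFM, Remark 5.1].

**Theorem C.** *Let $\psi$ be irrational.*

1. *For every ordering of the colours, the image of the Miura homomorphism is isomorphic to $Y_{L,M,N}[\psi]$.*
2. *If $LMN>0$, every homogeneous strong generating set of $Y_{L,M,N}[\psi]$ has an element of each positive weight.*
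3. *For transcendental $\psi$, the algebra $\mathrm W(\dot{\mathfrak{gl}}_{n|m})$, defined in [BFM] by screening operators, is $Y_{m,0,n}[\psi]$.*
4. *For the colours $(1,2,3)$, the joint kernel of the screening operators is strictly larger than $Y_{1,1,1}[\psi]$.*

Parts 2 and 4 correct two expectations of [PR2], recorded as conjectures in [CL]. The first was that $Y_{L,M,N}$ always has strong generating type $(1,2,\dots,(L+1)(M+1)(N+1)-1)$. The second was that it always equals the kernel of the screenings. We do not treat cosets at rational $\psi$, or the conjectures of [BFM] on resolutions and module categories.

### 1.4. Method

We deform the superdimension $M-L$ using Deligne's category. This gives a vertex algebra over $\mathbb C[[s]]$, and $Y_{L,M,N}$ is the quotient of its special fibre by a step of the Jantzen filtration. We embed $W_{1+\infty}$ in each such deformation. Counting all zeros of the Kac determinant at once then shows that every one of these embeddings is onto.

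The use of Sergeev's invariant theory for this problem was suggested in [CL]. Vertex algebras in Deligne's category appear in [Z].

## 2. Conventions and quoted results

Unless stated otherwise, vertex superalgebras are $\frac12\mathbb Z_{\ge0}$-graded, with weight spaces free of finite rank and weight $0$ spanned by the vacuum. The Virasoro modes of a conformal vector $T$ are written $T_m$, and we require $T_1$ to kill weight $1$. Juxtaposition denotes the right-nested normally ordered product. A *word* in given vectors is an iterated product $(\cdot)_{(m)}(\cdot)$ of these vectors and the vacuum.

The *two-point form* in weight $d$ is defined by $u_{(2d-1)}v=(u,v)\mathbf 1$. We write $\det\mathcal V_d$ for its determinant on $\mathcal V_d$. We use two standard facts about a conformal vertex superalgebra $\mathcal V$ over a field.

**(F1)** On the decomposition of $\mathcal V$ into derivatives of quasi-primary vectors, the two-point form and the invariant form [Li] agree up to nonzero factors. Hence $\det\mathcal V_d$ is the Kac determinant up to a constant, and $\mathcal V$ is simple exactly when all $\det\mathcal V_d$ are nonzero.

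**(F2)** If $\mathcal V$ is simple and $u\ne0$ is even, the vectors $u_{(m)}v$ span $\mathcal V$. Indeed, the $v_{(m)}u$ span the ideal generated by $u$ [LL, §4.5]. The span of the $u_{(m)}v$ is $\partial$-stable, so it contains them by skew-symmetry. No condition on the grading is needed here.

Put
$$c(x)=\prod_{i=1}^3\frac{x-h_i}{h_i},\qquad \lambda(x)=\prod_{i=1}^3\frac{h_i}{x-2h_i},$$
and let $\mathcal H$ be the rank one Heisenberg vertex algebra. Besides the construction of $W$-algebras in [KW], we quote the following results.

**(Q1)** [FF, AM] Put $\alpha=h_3/\sqrt\psi$, and let $\phi_1,\dots,\phi_\nu$ be orthonormal Heisenberg currents. Then $Y_{0,0,\nu}[\psi]$ is freely generated by the coefficients $U_1,\dots,U_\nu$ of
$$(\alpha\partial+\phi_1)\cdots(\alpha\partial+\phi_\nu)=\sum_k U_k(\alpha\partial)^{\nu-k}.$$
For transcendental $\psi$ it is the joint kernel of the operators $\operatorname{Res}e^{(\phi_{i+1}-\phi_i)/\sqrt\psi}(z)$.

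**(Q2)** [CL, §3] The $W$-algebras of a Lie superalgebra with a nondegenerate invariant form are simple at generic level. So $W^\psi(n,V)$ is simple for generic $\psi$. (An automorphism $a\mapsto a+\text{const}\cdot\operatorname{str}(a)\mathrm{Id}$ carries our form to a multiple of $\operatorname{str}(ab)$.)

**(Q3)** If $V$ is purely even and $\psi$ is irrational, then $W^\psi(n,V)$ is simple. Indeed, the equivariant $W$-algebra of $(\mathfrak{sl}_N,f)$ is simple. At irrational level it contains $W^k(\mathfrak{sl}_N,f)$ as a subalgebra which is also a module direct summand ([Ar, §6], [CDN, §2.4]). Apply (F2) and project onto this summand.

**(Q4)** Linshaw's algebra $\mathcal W_\infty(c,\lambda)$ [Lin] is defined over $\mathbb C[c,\lambda]$ and is freely generated in weights $2,3,4,\dots$. It is generated by a Virasoro vector of central charge $c$ and a weight $3$ primary of norm $c/3$. Changing the sign of that primary is an automorphism. By [CL, §6], for $N\ge\max(M,3)$ and generic $\psi$, the algebra $Y_{0,M,N}[\psi]$ is $\mathcal H$ tensored with a quotient of $\mathcal W_\infty(c(x),\lambda(x))$, where $x=Mh_2+Nh_3$.

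**(Q5)** [S, BR, K] The Schur module $S_\mu V$ is nonzero exactly when the cell $(M+1,L+1)$ is not in $\mu$. If in addition $(M,L)\in\mu$, or if $LM=0$, it is typical, hence projective as a $GL(V)$-module.

## 3. The algebra $W_{1+\infty}$

### 3.1. Interpolation in the rank

In (Q1) we have $U_k=\sum_{|I|=k}U_I$, where
$$U_I=(\alpha\partial+\phi_{i_1})\cdots(\alpha\partial+\phi_{i_k})\cdot1,\qquad I=\{i_1<\dots<i_k\}.$$
Expand a word in the $U_k$ as a sum over tuples of subsets, and set $\phi_i=0$ for $i>e$ in the result. A term depends only on its indices $\le e$ and on the relative order of its other indices. So the sum is polynomial in $\nu\ge e$.

Consider the PBW monomials in the $\partial^jU_k$ of weight at most $e$. After this restriction, their parts of highest polynomial degree are the monomials in derivatives of the elementary symmetric polynomials of $\phi_1,\dots,\phi_e$. These are linearly independent and do not depend on $\nu$. By triangularity, every structure constant in the PBW basis is polynomial in $\nu$ for large $\nu$.

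These polynomials define a vertex algebra $A$ over $\mathbb C[\nu,\alpha]$, freely generated by $U_1,U_2,\dots$ (cf. [P]). The rank of $A_d$ is the number $\mathrm{pp}(d)$ of plane partitions of $d$. We put $x=\nu h_3$ and write $A(x)$ for the specializations.

### 3.2. Low weights

Let $\rho_i=\frac{\nu+1}2-i$, and let primes denote derivatives. Define $J=U_1$ and
$$T=\tfrac12J^2-U_2+\tfrac{\alpha(\nu-1)}2\partial J=\tfrac12\sum\phi_i^2+\alpha\sum\rho_i\phi_i',$$
$$\begin{aligned}Z&=U_3-JU_2+\tfrac13J^3+\tfrac\alpha2J\partial J+\tfrac{\alpha(\nu-2)}2\partial T-\tfrac{\alpha^2(\nu-1)(\nu-2)}6\partial^2J\\&=\tfrac13\sum\phi_i^3+\alpha\sum\rho_i\phi_i\phi_i'+\tfrac\alpha2\sum_{i<j}(\phi_i'\phi_j-\phi_i\phi_j')+\tfrac{\alpha^2}2\sum\bigl(\rho_i^2-\tfrac{\nu^2-1}{12}\bigr)\phi_i''.\end{aligned}$$
Then $T$ is a conformal vector of central charge $c(x)+1$, and $J$ is primary with $(J,J)=\nu$. Wick's theorem gives $J_1Z=2T$, $J_2Z=J_3Z=T_1Z=0$, and
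$$(Z,Z)=\tfrac\nu6\bigl[4-\alpha^2(\nu-1)(5\nu+8)+\alpha^4(\nu^2-1)(\nu^2-4)\bigr].\tag{1}$$
The three terms come from the cubic, quadratic and linear parts of $Z$.

For $\nu\ne0$ put
$$T^\circ=T-\frac{J^2}{2\nu},\qquad w=\frac2\nu JT-\frac2{3\nu^2}J^3,\qquad Z^\circ=Z-w.$$
Both $T^\circ$ and $Z^\circ$ commute with $J$, and $Z^\circ$ is primary. We have
$$(w,w)=\frac{2c(x)+2/3}{\nu},\qquad (Z^\circ,Z^\circ)=(Z,Z)-(w,w)=\frac{c(x)}{6\nu\lambda(x)}.\tag{2}$$
The bases $J^2,\partial J,T^\circ$ and $J^3,J\partial J,\partial^2J,JT^\circ,\partial T^\circ,Z^\circ$ are orthogonal. So, up to nonzero constants,
$$\det A_1=x,\quad\det A_2=x^3\prod_i(x-h_i),\quad\det A_3=x^6\prod_i(x-h_i)^3(x-2h_i).\tag{3}$$
This is the formula of Theorem B for $d\le3$.

**Lemma 3.1.** *Put $P_1=J$ and $P_{k+1}=k^{-1}Z_{(1)}P_k$. The $P_k$ freely generate $A$. In particular $J$ and $Z$ generate $A$.*

*Proof.* The *symbol* of a vector in a Heisenberg algebra is obtained by setting all derivatives to zero. Only single contractions with $\frac13\sum\phi_i^3$ contribute to the symbol of $Z_{(1)}u$. So $Z_{(1)}$ acts on symbols as $\sum\phi_i^2\,\partial/\partial\phi_i$, and $P_k$ has symbol $\sum\phi_i^k$. By Newton's identities, $P_k$ is $(-1)^{k-1}kU_k$ plus PBW monomials in $U_1,\dots,U_{k-1}$. ∎

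### 3.3. The degree of the determinant

**Lemma 3.2.** *If $\alpha\ne0$, then $\det A_d$ has degree exactly $d\cdot\mathrm{pp}(d)$ in $\nu$.*

*Proof.* For a PBW monomial $u=\prod_a\partial^{j_a}U_{k_a}$ put $\delta(u)=\sum_a(k_a-\frac12)$. Expand $(u,v)$ over tuples $(I_a)$, with one subset for each factor of $u$ and of $v$.

Every monomial of $U_I$ involves $\phi_{\max I}$. So a term vanishes unless each $\max I_a$ also lies in another subset of the tuple. In that case $|\bigcup I_a|\le\delta(u)+\delta(v)$. Hence $\deg_\nu(u,v)\le\delta(u)+\delta(v)$.

Equality of cardinalities requires that the subsets be matched in pairs with a common maximum, with no other overlaps. Then only the linear terms $\alpha^{k-1}\partial^{k-1}\phi_{\max I}$ contribute. By normal ordering, each pair joins a factor of $u$ to a factor of $v$.

The number of pairs of subsets of sizes $k,k'$ with a common maximum is asymptotic to
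$$\frac{\nu^{k+k'-1}}{(k-1)!(k'-1)!}\int_0^1y^{k+k'-2}\,dy.$$
The contraction of $\partial^a\phi$ with $\partial^{a'}\phi$ is $(-1)^a(a+a'+1)!=(-1)^a\int_0^\infty z^{a+a'+1}e^{-z}dz$. Attach to $\partial^jU_k$ the function
$$y^{k-1}z^{j+k-1}\in L^2\bigl([0,1]\times[0,\infty),\,ze^{-z}dy\,dz\bigr).$$
These functions are linearly independent. Up to nonzero row and column factors, the coefficients of $\nu^{\delta(u)+\delta(v)}$ form the Gram matrix of the corresponding monomials in the symmetric algebra of this Hilbert space. That matrix is positive definite. Thus $\deg\det A_d=\sum_u2\delta(u)$.

The generators $\partial^{m-k}U_k$ $(1\le k\le m)$ of weight $m$ occur equally often among the monomials of weight $d$. The average of $2k-1$ over them is $m$. So $\sum_u2\delta(u)=d\cdot\mathrm{pp}(d)$. ∎

## 4. The cosets

Fix $n\ge0$. Write $W=W^\psi(n,V)$, $G=GL(V)$ and $\mathfrak a=\mathfrak{gl}(V)$. Let $\mathfrak a_+$ and $\mathfrak a_-$ be spanned by the positive and negative modes of $\widehat{\mathfrak{gl}}(V)_{\psi-1}\subset W$. The algebra $W$ is conformal, and these currents are primary of weight $1$ [KW].

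### 4.1. Naturality in $V$

Let $\mathcal D$ be Deligne's category $\operatorname{Rep}(GL_t)$ over $\mathbb Q[t,\psi^{\pm1},(\psi-1)^{-1}]$. We only use finite sums of the objects $S_\mu V\otimes S_{\mu'}V^*$ and their parity shifts. Morphisms are linear combinations of composites of permutations, contractions and coevaluations, with a closed loop equal to $t$. We call such maps *natural*.

Morphism spaces are free of finite rank. For given objects, evaluation at $V=\mathbb C^{M|L}$, $t=M-L$, is surjective onto the $G$-equivariant maps, and it is bijective once $M$ is large [S, BR, CW]. In particular, identities between natural maps can be tested on $V=\mathbb C^m$ for large $m$.

Let $E_0$ and $E$ be even graded vector spaces with characters $(q+\dots+q^n)/(1-q)$ and $q^{(n+1)/2}/(1-q)$. Put
$$S=\operatorname{Sym}\bigl(E_0\oplus E\otimes V\oplus E\otimes V^*\bigr).$$

**Lemma 4.1.** *There are $G$-equivariant identifications $W=U(\mathfrak a_-)\otimes S=\operatorname{Sym}(\mathfrak a_-)\otimes S$ under which all products, the currents and the conformal vector are natural.*

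*Proof.* Let $n\ge1$, and give $\mathfrak g=\mathfrak{gl}(\mathbb C^n\oplus V)$ its Dynkin grading. We follow the proof of [KW, Theorem 4.1].

The reduction complex is the tensor product of a factor with cohomology $\mathbb C$ and a subcomplex $\mathcal K$. The latter is generated by currents indexed by $\mathfrak g_{\le0}$, neutral fields indexed by $\mathfrak g_{1/2}$, and ghosts indexed by $\mathfrak g_{>0}^*$. Their operator products are linear, with coefficients built from brackets and supertraces. After PBW symmetrization, $\mathcal K$ is therefore a symmetric algebra with natural products and a natural differential. The projection onto $\mathcal K$ is natural, hence so is the conformal vector.

Give the $j$-th derivative of a generator degree $j+\frac12$. The differential is $d_0+d'$, where $d'$ raises degree. Here $d_0$ is the derivation induced by the surjection $\mathfrak g_{\le0}\oplus\mathfrak g_{1/2}\to\mathfrak g_{>0}^*$ given by $\operatorname{ad}f$. Its kernel is
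$$\mathfrak g^f=\mathfrak a\oplus\mathbb C^n\oplus V\oplus V^*.$$
These summands lie in weight $1$, in weights $1,\dots,n$, and (the last two) in weight $\frac{n+1}2$.

The $\mathfrak{sl}_2$-triple splits this surjection naturally. This gives a natural contraction of $(\mathcal K,d_0)$ onto $\operatorname{Sym}(\mathbb C[\partial]\otimes\mathfrak g^f)$. The series in the homological perturbation lemma terminate in each weight. They give a natural contraction of $(\mathcal K,d_0+d')$ onto the same space, which is thereby identified with $W$.

Finally, the symmetrized action of the currents defines a natural map $\operatorname{Sym}(\mathfrak a_-)\otimes S\to W$. It is unitriangular for the degree, so its inverse is natural. For $n=0$, only symmetrization and this last step are needed. ∎

### 4.2. The character

Let $\ell$ be the zero mode of the Sugawara vector of $\widehat{\mathfrak{gl}}(V)_{\psi-1}$. Let $P=W^{\mathfrak a_+}$, so that $Y_{L,M,N}[\psi]=P^G$.

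**Lemma 4.2.** *For irrational $\psi$ we have $W=P\oplus\mathfrak a_-W$, and $\ell$ is invertible on $\mathfrak a_-W$. Hence $P\cong S$ as graded $G$-modules.*

*Proof.* On both $P$ and $W/\mathfrak a_-W$, the operator $\ell$ acts as the quadratic Casimir of $\mathfrak a$ divided by $2(\psi-1)$. The Casimir has integer eigenvalues on $G$-modules. So these eigenvalues of $\ell$ lie in $\Lambda=\frac1{2(\psi-1)}\mathbb Z$.

Since $[\ell,a_m]=-ma_m$, induction on weight shows that the eigenvalues on $\mathfrak a_-W$ lie in $\mathbb Z_{>0}+\Lambda$. By irrationality, the sets $j+\Lambda$ $(j\in\mathbb Z)$ are disjoint. So the sum of the generalized eigenspaces with eigenvalues in $\Lambda$ is a complement to $\mathfrak a_-W$, and it contains $P$. It is killed by $\mathfrak a_+$, because no eigenvalue lies in $\mathbb Z_{<0}+\Lambda$. Hence it equals $P$. ∎

Put $\Gamma(X)=\operatorname{Hom}_{\mathcal D}(\mathbf 1,X)$. The Cauchy formula gives
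$$\Gamma(S)=\bigoplus_\mu\Gamma_\mu,\qquad\Gamma_\mu=\operatorname{Sym}(E_0)\otimes S_\mu E\otimes S_\mu E\otimes\Gamma(S_\mu V\otimes S_\mu V^*).\tag{4}$$
The last factor is free of rank one on the coevaluation. By (Q5), the kernel of the evaluation onto $S^G$ is the sum of the $\Gamma_\mu$ with $(M+1,L+1)\in\mu$.

For a plane partition $\pi$, define its *slice* to be the Young diagram
$$\{(b_2+1,b_1+1):b\in\pi,\ b_3-b_2=n\}.$$
By the transfer matrix formula [OR], used for this purpose in [GR], the plane partitions with slice $\mu$ have generating function
$$\prod_{i=1}^n\prod_{j\ge0}\frac1{1-q^{i+j}}\cdot s_\mu(q^{1/2},q^{3/2},\dots)\,s_\mu(q^{n+1/2},q^{n+3/2},\dots).\tag{5}$$
By homogeneity of $s_\mu$, this is the character of $\Gamma_\mu$. The box $\mathbf N$ corresponds to the cell $(M+1,L+1)$. This proves **Theorem A(3)**.

### 4.3. Simplicity of $W$

**Proposition 4.3.** *For irrational $\psi$ and every integer value of $t$, the two-point form $W_d\to W_d^*$ is an isomorphism in the specialized category $\mathcal D$. In particular $W^\psi(n,V)$ is simple for every $V$.*

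*Proof.* The object $W_d$ is isomorphic to its dual, so the form gives an element of $\operatorname{End}_{\mathcal D}(W_d)$. Let $F\in\mathbb Q[t,\psi]$ be the determinant of left multiplication by this element, with denominators cleared. For large $M$ and irrational $\psi$, we have $F(M-L,\psi)\ne0$ exactly when the form on $W^\psi(n,V)_d$ is nondegenerate.

By (Q2), $F(t_0,\cdot)$ is a nonzero polynomial for every integer $t_0$. By (Q3), $F(m,\cdot)$ has only rational roots for all large integers $m$.

Suppose $F$ had an irreducible factor of degree at least $2$ in $\psi$. By Hilbert's irreducibility theorem, it would stay irreducible of that degree for infinitely many positive integers $t=m$. This is a contradiction. Hence each $F(t_0,\cdot)$ is a nonzero product of rational polynomials of degree at most $1$, and has no irrational root. ∎

### 4.4. Proof of Theorem A(4)

The relative complex consists of the $G$-invariant vectors with no ghost zero modes. It is $(K^+\otimes K^-)^G$, where $K^+$ is the space of cochains of $\mathfrak a_+$ with values in $W$, and $K^-$ is the space of chains of $\mathfrak a_-$ with values in $\widehat{\mathfrak{gl}}(V)_{1-\psi}$.

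As in [FGZ], filter by the weight in $K^+$. The filtration is finite in each total weight. The associated graded differential is the sum of the two Chevalley–Eilenberg differentials.

Taking $G$-invariants is not exact, so we need equivariant homotopies. The complex $K^-$ is the Koszul resolution of $\mathbb C$. The usual contraction of its associated graded complex is $G$-equivariant. Symmetrization and the perturbation lemma then give an equivariant contraction of $K^-$ onto $\mathbb C$.

By Proposition 4.3, the invariant form identifies $W$ with the graded dual of $U(\mathfrak a_-)\otimes P$, exchanging $\mathfrak a_+$ and $\mathfrak a_-$. Dualizing the same contraction, we find that $K^+$ contracts equivariantly onto $P$.

The first page of the spectral sequence is therefore $P^G$, in degree zero. So the vertex algebra map $u\mapsto u\otimes\mathbf 1$ from $P^G$ to the cohomology is an isomorphism. ∎

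## 5. Deforming the superdimension

Extend scalars to the ring of rational functions of $(t,\psi)$ that are regular on $\mathbb Z\times(\mathbb C\setminus\mathbb Q)$. By Lemma 4.1, $\Gamma(W)$ is a vertex algebra over this ring.

The Casimir kills invariants, so $\ell$ maps $\Gamma(W)$ into $\Gamma(\mathfrak a_-W)$. By Lemma 4.2 for large $V$, the determinant of $\ell$ on each weight space of $\Gamma(\mathfrak a_-W)$ is a unit. Putting $\mathcal C=\ker\ell\subset\Gamma(W)$, we get
$$\Gamma(W)=\mathcal C\oplus\Gamma(\mathfrak a_-W),\qquad\mathcal C\cong\Gamma(S).\tag{6}$$
By Cayley–Hamilton, the projector onto $\mathcal C$ is a polynomial in $\ell$ in each weight.

Evaluation at $V$ maps $\mathcal C$ onto $P^G$. Testing on $V=\mathbb C^m$, we see that $\mathcal C$ is a vertex subalgebra commuting with the currents. In particular, the two summands in (6) are orthogonal for the two-point form. The conformal vector of $\mathcal C$ is that of $W$ minus the Sugawara vector.

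From now on $\psi$ is a fixed irrational number, $R=\mathbb C[[s]]$, $K=\mathbb C((s))$, and $\operatorname{ord}$ is the order in $s$. For a vertex algebra $C$ over $R$, define weight by weight
$$C^{(j)}=\{u\in C:(u,C)\subset s^jR\},\qquad C[r]=C/(sC+C^{(r+1)}).$$
Also put
$$e_d(x_0)=\sum_{|\pi|=d}\#\{b\in\pi:h(b)=x_0\}.$$

**Proposition 5.1.** *Let $t_0\in\mathbb Z$ and $x_0=nh_3-t_0$. Let $C$ be obtained from $\mathcal C$ by fixing $\psi$ and setting $t=t_0-s$.*

1. *$C_d$ has rank $\mathrm{pp}(d)$, and $\operatorname{ord}\det C_d=e_d(x_0)$.*
2. *If $M-L=t_0$, $N-M=n$ and $r=\min(L,M)$, then $x_0=h(\mathbf N)$ and evaluation gives $C[r]\cong Y_{L,M,N}[\psi]$.*
3. *If $x_0=0$, the form is divisible by $s$ in positive weights, and a generator $J$ of $C_1$ satisfies $J^3\notin sC$.*

*Proof.* For an object $X$ of $\mathcal D$ over $R$, put
$$\Gamma^j(X)=\{u\in\Gamma(X):\varphi\circ u\in s^jR\ \text{ for all }\varphi:X\to\mathbf 1\}.$$
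Every natural map preserves this filtration.

By Proposition 4.3, the form $W_d\to W_d^*$ is invertible over $R$. So every $\varphi:W_d\to\mathbf 1$ is the pairing with an element of $\Gamma(W_d)$. Since (6) is orthogonal, it follows that $C^{(j)}=C\cap\Gamma^j(W)$. The isomorphism $C\cong\Gamma(S)$ and its inverse are both induced by natural maps. Hence $C^{(j)}$ corresponds to $\Gamma^j(S)$.

On $S_\mu V\otimes S_\mu V^*$, the composite of coevaluation and evaluation is a nonzero rational multiple of $\prod_{(i,j)\in\mu}(t+j-i)$. Its order in $s$ is
$$o(\mu)=\#\{(i,j)\in\mu:i-j=t_0\}.$$
Therefore
$$C^{(j)}\cong\bigoplus_\mu s^{\max(j-o(\mu),0)}\,\Gamma_\mu.\tag{7}$$

(1) By (7), the elementary divisors of the form are the $s^{o(\mu)}$, with graded multiplicities (5). Since $\psi$ is irrational, $h(b)=x_0$ means $b_3-b_2=n$ and $b_2-b_1=t_0$. A plane partition with slice $\mu$ has exactly $o(\mu)$ such boxes.

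(2) The cell $(M+1,L+1)$ is the $(r+1)$-st cell on the diagonal $i-j=t_0$. It lies in $\mu$ exactly when $o(\mu)\ge r+1$. Now compare (7) with the kernel of evaluation described after (4).

(3) Here $n=t_0=0$. Then $E_0=0$ and $o(\mu)\ge1$ for $\mu\ne\varnothing$, which gives the first claim. For the second, evaluate at $V=\mathbb C^{1|1}$. Zhu's commutative algebra $W/W_{(-2)}W$, modulo the currents, is $\operatorname{Sym}(V\oplus V^*)$. There $J$ maps to a nonzero multiple of the canonical quadratic invariant, whose cube is nonzero. ∎

## 6. Triality and the determinant formula

Fix $x_0\in\mathbb Z+\mathbb Z\psi$. Put $x=x_0+s$, and let $A_R$ be the corresponding base change of $A$.

**Definition.** A *model at $x_0$* is a conformal vertex algebra $C$ over $R$ with the following properties.

- **(M1)** $C\otimes\bar K\cong\mathcal H\otimes\mathcal W_\infty(c(x),\lambda(x))$ as conformal vertex algebras.
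- **(M2)** $\operatorname{ord}\det C_d=e_d(x_0)$ for all $d$.
- **(M3)** If $x_0=0$, the conclusions of Proposition 5.1(3) hold.

This definition is unchanged by permuting the $h_i$. It is also unchanged by multiplying the $h_i$, $x_0$ and $s$ by a common nonzero constant.

**Lemma 6.1.** *Both $A_R$ and the algebras of Proposition 5.1 satisfy* (M1). *In particular the latter are models.*

*Proof.* Let $\psi$ vary again for a moment. Consider $A$ and $\mathcal C$ over the rational functions with no pole along the line where $\psi$ takes our fixed value. By Lemma 3.2 and Proposition 5.1(1), their forms are unimodular over this local ring.

In each of them, weight $1$ is spanned by a current with invertible norm. Its zero mode vanishes, since it does so at large integer values of $\nu$, respectively $t$. So the algebras split as $\mathcal H\otimes A^\circ$ and $\mathcal H\otimes\mathcal C^\circ$. Both second factors have the character of $\mathcal W_\infty$. Each has a Virasoro vector $T^\circ$, and its weight $3$ space is spanned by $\partial T^\circ$ and a primary $X^\circ$ of invertible norm.

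Take a word of weight $0$ in $T^\circ,X^\circ$ with $j$ letters $X^\circ$. Let $p(c,\lambda)$ be the value of the same word in the generators of $\mathcal W_\infty$; it vanishes for odd $j$. By (Q4), the central charge of $T^\circ$ is $c(x)$ and our word has the value
$$p\bigl(c(x),\lambda(x)\bigr)\,\bigl(3(X^\circ,X^\circ)/c(x)\bigr)^{j/2}$$
whenever $\psi$ is generic and $\nu$, respectively $t$, is a large integer. For $\mathcal C$ we use $x=nh_3-t$. These points are Zariski dense, so the formulas hold identically.

Now pass to $\bar K$ and normalize $X^\circ$. All words of weight $0$ then have the same values in $A^\circ$, $\mathcal C^\circ$ and $\mathcal W_\infty$. By Lemma 3.1 we can choose words forming a basis of $A^\circ$, and their Gram matrix is nonsingular. In the other two algebras the same words have the same Gram matrix, so they form bases by a dimension count. The coordinates of any word are determined by its pairings with these bases. Hence the three algebras are isomorphic. ∎

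**Lemma 6.2.** *For every model $C$ at $x_0$ there is a conformal embedding $A_R\to C$.*

*Proof.* Identify $A_R\otimes\bar K$ with $C\otimes\bar K$ using (M1). This algebra has an automorphism $\theta$ that fixes $J$ and $T$ and sends $Z^\circ$ to $-Z^\circ$. By Lemma 3.1, it suffices to show that $C$ contains $J$ and one of $Z$, $\theta Z$. By (3) and (M2), $\det A_d$ and $\det C_d$ have the same order for $d\le3$.

*Weights 1 and 2.* Write $C_1=R\cdot aJ$ with $a\in\bar K$. Then $a^2\in R^\times$, so $a\in R^\times$ and $J\in C$. Since $T\in C$, we have $(A_R)_2\subset C_2$. The determinants force equality.

*A lattice in weight 3.* Let $D$ be the $R$-span of $J^3,J\partial J,\partial^2J,JT,\partial T$. Then $D\subset C_3$ and $(A_R)_3=D\oplus RZ$. We claim that
$$u\in D\otimes K\ \text{ and }\ J_1u,\,T_1u\in C_2\quad\Longrightarrow\quad u\in D+Rw.\tag{8}$$
The operator $J_1$ sends $w,\ JT,\ \partial T$ to $2T,\ \nu T+J^2,\ \partial J$, which form an $R$-basis of $C_2$. Also $T_1w=0$. So after subtracting an element of $D+Rw$, we may assume $J_1u=0$.

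Then $u$ is a $K$-linear combination of $\partial^2J$ and $J\partial J-\nu\partial T$. The operator $T_1$ sends these to $6\partial J$ and $2J^2-4\nu T$, which are independent modulo $s$. So the coefficients lie in $R$. This proves (8).

If $x_0\ne0$, then $\nu$ is a unit and $w\in D$. If $x_0=0$, then $(D+Rw)/D\cong R/s^2$, and its socle is generated by $J^3/s$, which is not in $C$ by (M3). In both cases (8) gives $C_3\cap(D\otimes K)=D$. Hence $C_3=D\oplus RX$ for some $X$.

*The last generator.* Write $X=\gamma Z^\circ+u$ with $\gamma\in\bar K$ and $u\in D\otimes\bar K$. Pairing with $D$ shows that $u\in D\otimes K$. Comparing determinants gives $\gamma^2\in R^\times$, so we may assume $\gamma=1$. Since $J_1$ and $T_1$ kill $Z^\circ$, statement (8) applies to $u$. Changing $X$ by an element of $D$, we obtain
$$X=Z^\circ+aw,\qquad a\in R.$$
If $x_0\ne0$, this shows $Z\in C$.

If $x_0=0$, then (1) and (M3) give
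$$(a^2-1)(w,w)=(X,X)-(Z,Z)\in sR.$$
Since $c(0)=-1$, formula (2) shows that $(w,w)$ has a simple pole. So $a\equiv\pm1\pmod{s^2}$. As $s^2w\in D$, the lattice $C$ contains $Z^\circ+w=Z$ or $Z^\circ-w=-\theta Z$. ∎

**Theorem 6.3.** *Every model at $x_0$ is isomorphic to $A_R$.*

*Proof.* Proposition 5.1 and Lemma 6.1 give a model at $h(b)$ whenever $b_3\ge b_2$. Replacing $\psi$ by $1-\psi$ exchanges $h_2$ and $h_3$ and covers the remaining boxes. So a model exists at every $x_0\in\mathbb Z+\mathbb Z\psi$.

Let $C$ be any model at $x_0$, and let $\Phi:A_R\to C$ be the embedding of Lemma 6.2. It preserves the forms, so
$$\operatorname{ord}_{x=x_0}\det A_d=e_d(x_0)+2\operatorname{ord}\det\Phi_d\ \ge\ e_d(x_0).\tag{9}$$
Now $\sum_{x_0}e_d(x_0)=d\cdot\mathrm{pp}(d)$, which is the degree of $\det A_d$ by Lemma 3.2. Therefore $\det A_d$ has order exactly $e_d(x_0)$ at every $x_0$. By (9), every $\Phi_d$ is invertible. ∎

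**Proof of Theorem B.** For irrational $\psi$ we have just found all zeros of $\det A_d$, with their multiplicities. By Lemma 3.2 the leading coefficient is nonzero for all $\psi\ne0,1$, so the formula extends by continuity. The simplicity criterion follows from (F1). ∎

**Proof of Theorem A(1).** The triple attached to the parameter $-h_{\tau(2)}/h_{\tau(1)}$ is $(h_{\tau(1)},h_{\tau(2)},h_{\tau(3)})/h_{\tau(1)}$. By Proposition 5.1(2) and the symmetry of the definition of a model, each of the six algebras has the form $C[r]$ for a model $C$ at $h(\mathbf N)$. In each case $r=\min(L,M,N)$. By Theorem 6.3, all six are isomorphic to $A_R[r]$. ∎

## 7. Ideals

We prove **Theorem A(2)**. Let $x_0=h(\mathbf N)$, and let $\mathbf N^0$ be the unique box with $h(\mathbf N^0)=x_0$ and smallest coordinate $0$. Let $I_r$ be the kernel of $A(x_0)\to A_R[r]$, and put $I_{-1}=A(x_0)$.

We know that $A(x_0)/I_r$ is the corner algebra with labels $\mathbf N^0+(r,r,r)$. So the character of $I_r$ counts the plane partitions containing that box. Its lowest weight is $\prod_i(N_i^0+r+1)$, with multiplicity one. It remains to show that there are no other ideals.

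**Lemma 7.1.** *Every nonzero ideal of $A(x_0)/I_r$ contains $I_{r-1}/I_r$.*

*Proof.* Write $A(x_0)/I_r=P^G\subset W$ as in §4. Ideals are graded, so take a nonzero homogeneous vector $u$ in the ideal. By Proposition 4.3 and (F2), we have $W=\sum_mu_{(m)}W$.

The modes of $u$ commute with the currents, so they preserve both $P$ and $\mathfrak a_-W$. Hence $P=\sum_mu_{(m)}P$. For each $d$, finitely many modes of $u$ therefore give a $G$-equivariant surjection $\bigoplus_{d'}P_{d'}\to P_d$.

If $Q\subset P_d$ is a projective submodule, its inclusion lifts through this surjection. So $Q^G\subset\sum_mu_{(m)}P^G$, which lies in the ideal.

By (7), $I_{r-1}/I_r$ is spanned by the invariants in those summands $S_\mu V\otimes S_\mu V^*$ of $P\cong S$ that have $o(\mu)=r$. For these $\mu$, the module $S_\mu V$ is projective by (Q5). Hence so is its tensor product with $S_\mu V^*$. ∎

By induction on $r$, every ideal containing $I_r$ is some $I_j$. Let $I$ be any nonzero ideal, and let $j$ be largest with $I\subset I_j$. Then $I+I_r=I_j$ for all $r>j$. In any given weight, $I_r$ vanishes for large $r$. Thus $I=I_j$. In particular, the lowest vector of $I_r$ generates $I_r$. ∎

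## 8. Free fields

### 8.1. The Miura homomorphism

Splitting the product in (Q1) into two blocks gives
$$\Delta U_k=\sum_{i+j+l=k}\binom{\nu'-i}{l}\alpha^l\,U_i\otimes\partial^lU_j.$$
By polynomiality, this defines coassociative homomorphisms $A(x'+x'')\to A(x')\otimes A(x'')$ for all parameters. The formulas of §3.2 give
$$\Delta T=T\otimes1+1\otimes T+\tfrac\alpha2(\nu''\,\partial J\otimes1-\nu'\,1\otimes\partial J).\tag{10}$$
They also show that $\Delta Z-Z\otimes1-1\otimes Z$ is a linear combination of $J\otimes\partial J$, $\partial J\otimes J$, and the vectors $\partial T,\partial^2J$ of the two factors.

For a colour $\kappa$, the quotient $A(h_\kappa)/I_0$ has the character of one boson. So it is the Heisenberg algebra generated by $J$, of level $k=h_\kappa/h_3$. In it $T^\circ=Z^\circ=0$, and hence $Z=J^3/3k^2$.

For colours $\kappa_1,\dots,\kappa_p$, the iterated coproduct now gives the Miura homomorphism of [PR2],
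$$A(h(\mathbf N))\longrightarrow\mathcal H_{\boldsymbol\kappa}=\bigotimes_iA(h_{\kappa_i})/I_0.$$
Put $k_i=h_{\kappa_i}/h_3$, and write the $i$-th current as $k_iy_i$, so that $(y_i,y_i)=1/k_i$. Then $Z$ maps to $\frac13\sum k_iy_i^3$ plus terms of lower polynomial degree. As in Lemma 3.1, the image of $P_j$ has symbol
$$p_j=\sum_ik_iy_i^j.$$

### 8.2. Proof of Theorem C(1)

For a graded space $B$, put
$$g(B)=\limsup_{\varepsilon\to0^+}\frac{6\varepsilon}{\pi^2}\log\operatorname{ch}B(e^{-\varepsilon}).$$
Let $B$ be the Miura image. The Jacobian of $p_1,\dots,p_p$ is a nonzero multiple of the Vandermonde determinant. So these polynomials and all their derivatives are algebraically independent. Comparing terms of highest degree gives, coefficientwise,
$$\prod_{j=1}^p\prod_{i\ge0}(1-q^{i+j})^{-1}\le\operatorname{ch}B\le\prod_{i\ge1}(1-q^i)^{-p}.$$
Hence $g(B)=p=L+M+N$. Since $g(A)=\infty$, Theorem A(2) shows that $B=A(h(\mathbf N))/I_j$ for some $j\ge0$.

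Next we show that $g(Y_{L,M,N})\ge L+M+N$ for all labels. Fix an integer $H$. Take all boxes $b$ with $b_i<N_i+H$ for every $i$, and with $b_i<N_i$ for at least two values of $i$. There are $O(H)$ such boxes. To them we may add, independently, an arbitrary order ideal in each of the three blocks
$$\{b:\ b_i<N_i,\ \ N_l\le b_l<N_l+H\text{ for }l\ne i\}.$$
The result is a plane partition with a pit at $\mathbf N$. By MacMahon's formula, the $i$-th block contributes
$$\prod_{a=1}^{N_i}\prod_{a'=1}^H\frac{1-q^{a+a'+H-1}}{1-q^{a+a'-1}}.$$
Taking $H=\lfloor\varepsilon^{-3/2}\rfloor$ gives the inequality.

Applied to $B$, this inequality shows $j\le r$. By induction on $r$, each quotient by $I_j$ with $j<r$ is a Miura image in $p-3(r-j)$ bosons, and so has $g<p$. Therefore $j=r$. ∎

### 8.3. Proof of Theorem C(2)

Taking symbols kills derivatives and turns normally ordered products into products. So the symbols of any strong generating set generate the algebra $\mathbb C[p_1,p_2,\dots]$.

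Choose one boson of each colour, with indices $i,i',i''$. Then $k_i+k_{i'}+k_{i''}=0$. Substitute $y_i=y_{i'}=y$ and $y_{i''}=y+\eta$, where $\eta^2=0$, and set the other variables to zero. Then
$$p_j\mapsto jk_{i''}y^{j-1}\eta\ne0,$$
while every product of two elements of positive weight maps to $0$. So a generator of weight $j$ is needed for every $j\ge1$. ∎

This obstruction for deformed power sums is due to Sergeev and Veselov [SV].

### 8.4. Screening operators

For adjacent bosons of different colours $\kappa,\kappa'$, the screening operator of [BFM, LS] is $Q=\operatorname{Res}e^\beta(z)$, where
$$\beta=\frac{h_\kappa h_{\kappa'}}{h_3\sqrt\psi}\,(y_{i+1}-y_i).$$
For adjacent bosons of the same colour $\kappa$, one uses the same formula with either choice of $\kappa'\ne\kappa$.

The Miura image lies in $\ker Q$ [LS, PR2]. Here is a short proof in our normalization. By coassociativity we may assume $p=2$. The vector $\beta$ is orthogonal to $J$, and by (10), $e^\beta$ is primary of weight $1$. So $Q$ kills $J$ and $T$. It remains to treat $Z^\circ$.

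For equal colours, $Z^\circ$ maps to zero by the character formula. For different colours, $(\beta,\beta)=1$ and $Z^\circ$ lies in the rank one algebra generated by $\beta$. The operator $Q$ maps weight $3$ of this algebra to a two-dimensional space, on which the next application of $Q$ is nonzero. Since $Q^2=0$, the image is the line spanned by $Q\partial^2\beta=-\partial^2e^\beta$. This vector is not primary, whereas $QZ^\circ$ is. So $QZ^\circ=0$.

**Proof of Theorem C(3).** By (Q1) we may assume $n,m\ge1$. Take $n$ bosons of colour $3$ followed by $m$ of colour $1$. Put $\hbar=1/\psi$ and $u_i=y_i/\sqrt\psi$. Then $(u_i,u_i)$ equals $\hbar$ for $i\le n$ and $1-\hbar$ for $i>n$.

The operators $Q_i=\operatorname{Res}e^{u_{i+1}-u_i}(z)$ form the system $\mathfrak S_3$ of [BFM], with $\hbar=-\epsilon_2/\epsilon_3$ in their notation. Their joint kernel is $\mathrm W(\dot{\mathfrak{gl}}_{n|m})$ by definition. It contains $Y_{m,0,n}[\psi]$, so it suffices to bound its character from above.

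By (Q1), the joint kernel of the $Q_i$ with $i\ne n$ is freely generated by the coefficients of
$$\prod_{i\le n}\bigl((1-\hbar)\partial+u_i\bigr)\qquad\text{and}\qquad\prod_{i>n}(\hbar\partial+u_i),$$
expanded in powers of $(1-\hbar)\partial$ and $\hbar\partial$ respectively. In the PBW basis, $Q_n$ has entries in $\mathbb Q[\hbar]$. So it suffices to bound the kernel of this matrix at $\hbar=0$, where the PBW monomials remain linearly independent.

At $\hbar=0$, the first factor is the algebra $\mathcal O$ of polynomial functions on the space of monic differential operators $\mathcal L$ of order $n$ over $\mathbb C[[z]]$. Here $\mathcal L=(\partial+u_1)\cdots(\partial+u_n)$.

The last $m$ bosons lie in the algebra $\mathcal F$ of free fermions $\xi_a=e^{u_{n+a}}$ and $\xi_a^*=e^{-u_{n+a}}$. The $Q_i$ with $i>n$ become simple root vectors of $\mathfrak{gl}_m$. The second factor has $\mathfrak{gl}_m$-weight zero and is killed by them, so it lies in $\mathcal F^{GL_m}$. Finally,
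$$Q_n=\operatorname{Res}f(z)\xi_1(z),\qquad\text{where }(\partial+u_n)f=0,\quad f(0)=1.$$

Let $v$ be in the kernel, viewed as a function of $\mathcal L$ with values in $\mathcal F^{GL_m}$. Every solution of $\mathcal Lf=0$ with $f(0)=1$ arises from some factorization of $\mathcal L$, and such solutions span $\ker\mathcal L$. By $GL_m$-invariance, $v(\mathcal L)$ is killed by $\operatorname{Res}f\xi_a$ for every $f\in\ker\mathcal L$ and every $a$.

Use the solutions $f_j=z^j+O(z^n)$ for $0\le j<n$. Their higher coefficients have positive weight in $\mathcal O$. So the component of $v$ of lowest weight in $\mathcal O$ is killed by the modes $(\xi_a)_{(j)}$ with $0\le j<n$. It therefore lies in
$$\mathcal O\otimes\textstyle\bigwedge\bigl(\partial^i\xi_a,\ \partial^j\xi_a^*:\ i\ge0,\ j\ge n\bigr)^{GL_m}.$$
By the dual Cauchy formula, the character of this space is the sum of (5) over all $\mu$ with $\mu_1\le m$. This is the character of $Y_{m,0,n}[\psi]$. ∎

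**Proof of Theorem C(4).** For the colours $(1,2,3)$, the two screening vectors $\beta,\beta'$ are linearly independent and satisfy
$$(\beta,\beta)=(\beta,\beta')=(\beta',\beta')=1.$$
Hence the screening operators satisfy $Q^2=Q'^2=QQ'+Q'Q=0$.

The weight $3$ space of three bosons has dimension $22$. The map $(Q,Q')$ sends it to the sum of the level two spaces of two Fock modules, of total dimension $18$. Its image is killed by the three linear functionals
$$(v,v')\mapsto Qv,\qquad(v,v')\mapsto Q'v+Qv',\qquad(v,v')\mapsto Q'v'.$$
On either level two space, $Q$ and $Q'$ are independent functionals: on $a_{-2}$ applied to the highest vector, they take the values $-(\beta,a)$ and $-(\beta',a)$. So the three functionals are independent, and the image has dimension at most $15$.

The joint kernel thus has dimension at least $7$ in weight $3$. By Theorem A(3), $Y_{1,1,1}[\psi]$ has dimension $6$ there. ∎
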